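# Riemann–Hilbert problems with endlessly continuable functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound convolution products of arbitrarily many resurgent factors coupled by Cauchy kernels. It follows that the formal solutions of Riemann–Hilbert problems of steepest descent type are resurgent, with Borel singularities at periods. We deduce resurgence for Fisher–Hartwig expansions and for the strong coupling expansion of the cusp anomalous dimension.

## 1. Introduction

Throughout, $z$ is a large parameter. The Borel transform of $\tilde f=\sum_{k\ge0}f_kz^{-k}$ is $\hat f(\zeta)=\sum_{k\ge1}f_k\zeta^{k-1}/(k-1)!$. We use Écalle's notion of resurgence [E, CNP] in the form given to it by Kamimoto and Sauzin [KS1].

**Definition 1.1.** The series $\tilde f$ is *resurgent* if $\hat f$ converges near $0$ and is *endlessly continuable*. This means that to each $L>0$ corresponds a finite set $F_L$ such that $\hat f$ continues analytically along all Lipschitz paths of length $<L$ which start at $0$ and then avoid $F_L$. If every $F_L$ can be chosen in a set $\Lambda$, we say that *the singularities lie in $\Lambda$*.

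Kamimoto and Sauzin proved that resurgent series form a ring, and that substituting resurgent series without constant term into a convergent power series gives a resurgent series [KS1, KS2]. For series with singularities in a fixed discrete group, this is due to Sauzin [S].

Many asymptotic expansions come from a nonlinear operation of another kind, which is nonlocal: the solution of a Riemann–Hilbert problem. The Deift–Zhou method [DZ, DKMVZ, KMVV, DIK] typically ends with the following formal problem. We are given points $p_1,\dots,p_m\in\mathbb C$ and series
$$J_a(x,z)=1+\sum_{k\ge1}J_{a,k}(x)z^{-k},$$
whose coefficients are square matrices holomorphic in a punctured neighbourhood of $p_a$. There is then a unique series
$$\tilde R(x,z)=1+\sum_{k\ge1}R_k(x)z^{-k}$$
such that each $R_k$ is holomorphic on $\mathbb P^1\setminus\{p_1,\dots,p_m\}$ and vanishes at $\infty$, and such that the coefficients of $\tilde R_a:=\tilde RJ_a$ are holomorphic at $p_a$.

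We make two assumptions.

**(H1)** $Q\not\equiv0$ is meromorphic on a domain $X\subset\mathbb C$, with at most simple poles, and the flat metric $|Q|^{1/2}|dx|$ is complete on $X$. The set $S\subset X$ is closed and discrete. It contains the $p_a$ and the zeros and poles of $Q$.

**(H2)** With $\varphi_a(x)=\int_{p_a}^x\sqrt Q\,dx$, each $J_a$ is a finite sum
$$J_a=1+\sum_lB_{a,l}(x)\,\tilde\psi_{a,l}\big(z\varphi_a(x)\big).$$
The $\tilde\psi_{a,l}(\xi)\in\xi^{-1}\mathbb C[[\xi^{-1}]]$ are resurgent with singularities in $\mathbb Z$. The matrices $B_{a,l}$ are holomorphic in a punctured neighbourhood of $p_a$ on the Riemann surface of $\sqrt Q$, and they continue analytically along every path in $X\setminus S$.

In the usual $2\times2$ problems, $J_a=E_a(x)\tilde\Psi_a(z\varphi_a)E_a(x)^{-1}$, where $\tilde\Psi_a$ is the asymptotic series of an Airy, Bessel or confluent hypergeometric parametrix. Its Borel transform is hypergeometric, so (H2) only asks for the analytic continuation of $E_a$. No growth condition is imposed.

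Let $\Lambda$ be the group of *periods*, generated by the integrals of $\sqrt Q\,dx$ along paths with both ends in $S$. Our main result is

**Theorem 1.2.** *Assume (H1) and (H2). The following series are resurgent, with singularities in $\Lambda$:*

- *the Taylor coefficients of $\tilde R_a$ at $p_a$;*
- *the Taylor coefficients of $\tilde R$ at any point of $S\cup(\mathbb P^1\setminus X)$ other than the $p_a$.*

Any point of $X$ may be added to $S$. The group $\Lambda$ is in general dense, so the dependence of $F_L$ on $L$ is essential. The theorem is a nonlinear counterpart of the resurgence of saddle point expansions.

The first term of the Neumann series for $\tilde R$ leads to a Hadamard product, an operation studied for resurgent functions in [LSS]. The $n$-th term is an $n$-fold convolution in which consecutive factors are coupled by Cauchy kernels. As in [S, KS1], we continue it by deforming a simplex; Simpson [Si] used related deformations for iterated integrals. The deformations of [S, KS1] do not avoid the poles of the Cauchy kernels. The new ingredient is a flow which moves all the points $x_i$ by one common vector field, selected through finitely many linear statistics of the configuration.

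Our main application is the cusp anomalous dimension of planar $\mathcal N=4$ Yang–Mills theory. We take the Beisert–Eden–Staudacher equation [BES], in the matrix form of [BDP], as its definition. Thus $\Gamma_{\rm cusp}(g)=4g^2y_1$, where $(y_j)_{j\ge1}$ is the unique solution with $\sum j|y_j|^2<\infty$ of
$$y_i+\sum_{j\ge1}2j(-1)^{ij+j}\,y_j\int_0^\infty\frac{J_i(2gt)J_j(2gt)}{t(e^t-1)}\,dt=\delta_{i1}.\tag{1.1}$$
Here and in Section 6.1, $J_j$ is the Bessel function.

**Theorem 1.3.** *As $g\to+\infty$, $\Gamma_{\rm cusp}(g)$ has an asymptotic expansion $2g+\sum_{k\ge0}a_kg^{-k}$ with the following properties.*

1. *The series $\sum a_kg^{-k}$ is resurgent, with singularities in $2\pi\mathbb Z$.*
2. *The expansion is Borel summable in every non-real direction. Its sums $\Gamma^\pm$ in the directions of the upper and lower half-planes satisfy*
$$\Gamma_{\rm cusp}=\Gamma^\pm+\frac{1\pm i}{8}\,\mathfrak m^2\big(1+O(1/g)\big),\qquad \mathfrak m=\frac{\sqrt2\,(2\pi g)^{1/4}e^{-\pi g}}{\Gamma(5/4)}.$$
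3. *As $k\to\infty$,*
$$a_k\sim-\frac{\Gamma(k+1/2)}{4\pi\,\Gamma(5/4)^2\,(2\pi)^k}.$$

The scale $\mathfrak m$ is the $O(6)$ mass gap of Alday and Maldacena [AM]. These properties were derived formally or observed numerically in [BKK, BK, A, DH, BBL]. We know of no earlier proof of endless continuability, either for this series or for Deift–Zhou expansions in general.

**Remark 1.4.** Theorem 1.2 involves a single phase $\pm\int\sqrt Q\,dx$. It does not cover problems with several independent phases, nor expansions with powers of $\log z$. We prove summability only in Theorem 1.3.

Section 2 reformulates the main result as Theorem 2.2. In Section 3 we state the estimate on which it rests, Theorem 3.1, and Section 4 proves that estimate. Section 5 treats Toeplitz determinants, and Section 6 contains the proof of Theorem 1.3.

## 2. Moments of a formal Riemann–Hilbert problem

### 2.1. A refined version of Theorem 1.2

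Put $\Delta_a=J_a-1$, and let $P_a$ take the principal part at $p_a$. The conditions on $\tilde R$ amount to
$$\tilde R=1-\sum_aP_a(\tilde R\Delta_a),\tag{2.1}$$
which determines the $R_k$ recursively.

**Definition 2.1.** For $h$ holomorphic on $X\setminus S$, the *moment* of $h$ at $p_a$ is $\mathcal M_a(h)=\operatorname{Res}_{x=p_a}h\,\tilde R\,\Delta_a\,dx$.

**Theorem 2.2.** *Under (H1) and (H2), every moment is resurgent, with singularities in $\Lambda$.*

*Theorem 2.2 implies Theorem 1.2.* By (2.1),
$$\tilde R(x_0)=1-\sum_a\mathcal M_a\big((x_0-x)^{-1}\big).$$
Differentiating in $x_0$, or expanding at $x_0=\infty$, gives moments of rational functions without poles in $X\setminus S$. Moreover
$$\tilde R_a=1+(1-P_a)(\tilde R\Delta_a)-\sum_{b\ne a}P_b(\tilde R\Delta_b).$$
Apart from the constant $1$, the Taylor coefficients of this series at $p_a$ are sums of moments of powers of $x-p_a$. ∎

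### 2.2. The Neumann series

Every $p\in X$ has a local coordinate $t$ in which $Q\,dx^2=t^\kappa dt^2$, with $\kappa\ge-1$. We call a flat disc about $p$ *standard* if it is a round disc in such a coordinate.

Fix $\rho>0$ so small that the flat discs of radius $3\rho$ about the $p_a$ are standard and disjoint, contain no other point of $S$, and lie in the neighbourhoods of (H2). Write $\Delta=\Delta_b$ on the disc about $p_b$.

Fix $a$ and $h$. For $1\le i<n$, let $c_i$ be the union of the circles of flat radius $\rho(1+i/n)$ about $p_1,\dots,p_m$. Let $c_n$ be the circle of radius $2\rho$ about $p_a$. Iterating (2.1) gives the formally convergent sum
$$\mathcal M_a(h)=\sum_{n\ge1}\frac{(-1)^{n-1}}{(2\pi i)^n}\tilde N_n,\tag{2.2}$$
where
$$\tilde N_n=\oint_{c_1}\!\cdots\oint_{c_n}\Delta(x_1,z)\cdots\Delta(x_n,z)\,K_n\,dx_1\cdots dx_n,\qquad K_n=\frac{h(x_n)}{\prod_{i<n}(x_{i+1}-x_i)}.$$

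From now on, $C$ denotes constants independent of $n$. The circles are uniformly smooth, and consecutive ones are at distance at least $1/(Cn)$. Integrating in $x_1,x_2,\dots$ in turn, we get
$$\oint_{c_1}\!\cdots\oint_{c_n}|K_n|\,|dx_1|\cdots|dx_n|\le\big(C\log(n+1)\big)^n.\tag{2.3}$$

## 3. The Riemann surface $\hat X$ – an estimate for convolution products with Cauchy kernels

The form $\sqrt Q\,dx$ is holomorphic on the Riemann surface of $\sqrt Q$ over $X$. Let $\hat X_a$ be the universal cover of the component of this surface used in (H2), and choose $\hat p_a\in\hat X_a$ above $p_a$. Then $\varphi_a$ is a holomorphic function on $\hat X_a$ which vanishes at $\hat p_a$.

Put $\hat X=\bigsqcup_a\hat X_a$, with projection $\pi:\hat X\to X$, and let $\varphi$ equal $\varphi_a$ on $\hat X_a$. Put $\hat S=\pi^{-1}(S)$, so that $\varphi(\hat S)\subset\Lambda$. The metric $|d\varphi|$ is complete, and therefore closed balls are compact.

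Let $Y$ be the covering of $\hat X\setminus\hat S$ associated, on each component, with a small loop around $\hat p_a$. The $B_{a,l}$ are holomorphic on $Y$. We use the same letter for a point of $Y$ and for its image in $\hat X$.

Let $\mathcal T$ be the simply connected Riemann surface over $\mathbb C$ of the paths which start at $0$ and then avoid $\mathbb Z$ [S]. It contains a principal copy of the unit disc, and the $\hat\psi_{a,l}$ are holomorphic on it. Above $\hat X_a$, set
$$b(\tau,y)=d_a^{-1}\sum_lB_{a,l}(y)\hat\psi_{a,l}(\tau),$$
where $d_a\in\{1,2\}$ is the local degree of $\pi$ at $\hat p_a$.

Consider the manifold
$$\mathcal N_n=\big\{(\tau_i,y_i)_{i\le n}\in(\mathcal T\times Y)^n\;:\;x_i\ne x_{i+1}\text{ for }i<n\big\},\qquad x_i=\pi(y_i).$$
It carries a holomorphic function and a holomorphic matrix-valued form of top degree:
$$\Theta=\sum_i\tau_i\varphi(y_i),\qquad \omega=K_n\,b(\tau_1,y_1)\cdots b(\tau_n,y_n)\bigwedge_i d\tau_i\wedge dx_i.$$

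Let $\hat c_i$ be the lift of $c_i$ around the points $\hat p_b$. For $|\zeta|\le\rho/4$, define the chain
$$Z(\zeta)=\Big\{\tau_i=s_i\zeta/\varphi(y_i)\;:\;y_i\in\hat c_i,\ s_i\ge0,\ \sum s_i=1\Big\}\subset\Theta^{-1}(\zeta).$$
Its boundary lies in the hypersurfaces $\tau_i=0$.

The Borel transform of $\tilde\psi(z\varphi)$ is $\varphi^{-1}\hat\psi(\zeta/\varphi)$, and products become convolutions. Hence, with the appropriate orientation,
$$\int_0^\zeta\hat N_n=\int_{\bigcup_{0\le s\le1}Z(s\zeta)}\omega.\tag{3.1}$$
By the convolution formula and (2.3), on the disc $|\zeta|\le\rho/4$ we have
$$|\hat N_n|\le\frac{\big(C\log(n+1)\big)^n}{(n-1)!}.\tag{3.2}$$
The core of the paper is that this bound survives analytic continuation.

**Theorem 3.1.** *For every $L>0$ there is a finite set $F\subset\Lambda$, containing $0$, with the following property. For each $\delta>0$ there is $C$ such that every $\hat N_n$ continues analytically, and satisfies (3.2), along every piecewise $C^1$ path $\gamma$ which*

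- *starts at a point $\zeta_0$ with $|\zeta_0|\le\rho/4$,*
- *has length $<L$,*
- *stays at distance $\ge\delta$ from $F$.*

*The set $F$ does not depend on the $B_{a,l}$. The constant $C$ depends on them only through bounds on compact subsets of $Y$.*

*Theorem 3.1 implies Theorem 2.2.* The right side of (3.2) is summable, so the Borel transform of (2.2) converges near $0$.

Take a Lipschitz path of length $<L$ which starts at $0$ and then avoids $F$. After removal of a short initial piece, it stays at positive distance from $F$. Apply Theorem 3.1 to inscribed polygons prolonged by short segments. The $\hat N_n$ then continue along the path, with germs holomorphic in discs of a fixed radius, on which (3.2) holds. The series (2.2) converges uniformly on these discs. ∎

## 4. Proof of Theorem 3.1 – construction of a common deformation

### 4.1. Preliminaries

Let $\hat X(s)$ be the compact set of points at distance $\le s$ from some $\hat p_a$. Put
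$$r=2\rho+8L+2,\qquad \Sigma=\big\{\pi(y):y\in\hat X(r+1),\ y\in\hat S\text{ or }\varphi(y)=0\big\}.$$
The set $\Sigma$ is finite and contains the $p_a$.

Write $U_p(s)$ for the closed flat disc of radius $s$ about $p$. Choose $\varepsilon\le1/6$ so that the $U_p(4\varepsilon)$, $p\in\Sigma$, are standard and disjoint, and contain no point of $S$ except possibly their centres. Their preimages are disjoint unions of discs $U_{\hat p}(4\varepsilon)$ with $\pi(\hat p)=p$.

Let $A$ be obtained from $\hat X(r)$ by removing the open discs of radius $\varepsilon$ about the zeros of $\varphi$ in $\hat X(r+1)$. Choose $\varepsilon'>0$ with $|\varphi|\ge2\varepsilon'$ on $A$, and put $M=1+L/\varepsilon'$. Define
$$F=\Big\{\sum_j\nu_j\varphi(y_j)\;:\;\nu_j\in\mathbb Z,\ \sum|\nu_j|\le2M,\ y_j\in\hat X(2r+1)\cap\pi^{-1}(\Sigma)\Big\}.$$
This set is finite. None of these choices involves $\delta$.

At every point above $x\notin S$, we have $d\varphi=\pm\sqrt Q\,dx$. This gives the following observation.

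**(4.1)** *Let the points $y_j$ lie above $x\notin S$, and suppose $\sum\nu_j\,d\varphi(y_j)=0$. If $x$ moves in $X\setminus S$ and the $y_j$ follow it, then $\sum\nu_j\varphi(y_j)$ stays constant.*

We check that $F\subset\Lambda$. Let $y$ lie above $p\in\Sigma\setminus S$. There is a zero $y'$ of $\varphi$ above $p$, so $\varphi(y)=\varphi(y)\pm\varphi(y')$. Choose the sign for which the differentials cancel, and move $p$ to $p_1$. By (4.1), $\varphi(y)\in\Lambda$.

### 4.2. A vector field which lifts $\partial_\zeta$

We identify real vector fields with their $(1,0)$-parts, so they may be multiplied by complex functions. Let $q\ge1$ be an integer, to be fixed below. We use three kinds of fields on $\mathcal T\times Y$.

**(a)** Choose a smooth function $\eta\ge0$ on $\mathbb C$ with
$$|\nabla\eta|\le1,\qquad \operatorname{dist}(\tau,\mathbb Z)-\frac1{nq}\le\eta(\tau)\le\operatorname{dist}(\tau,\mathbb Z).$$
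Choose a smooth $\chi:\mathbb C\to[0,1]$ which equals $0$ on $|\varphi|\le\varepsilon'$ and $1$ on $|\varphi|\ge2\varepsilon'$. Put
$$v_0=\eta(\tau)\,\chi(\varphi)\,\bar\varphi\;\partial_\tau .$$
This is a variant of the field used in [S, KS1].

**(b)** Let $v_1,v_2,\dots$ be smooth fields on $X$ with compact support in $X\setminus S$ and flat norm $\le1$. Choose them dense, for uniform convergence, among the continuous fields with these two properties.

**(c)** For $p\in\Sigma$, let $e_p$ be the Euler field $(\varphi-\varphi(\hat p))\partial_\varphi$, multiplied by a smooth cutoff which equals $1$ on $U_p(2\varepsilon)$ and is supported in $U_p(3\varepsilon)$. In a standard coordinate the Euler field is $\frac2{\kappa+2}t\partial_t$. Thus $e_p$ is a smooth field on $X$ which vanishes on $S$.

Each of these fields acts on $\mathcal N_n$ by acting on all the pairs $(\tau_i,y_i)$ at once. The corresponding derivatives of $\Theta$ are
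$$g_0=\sum_i\eta(\tau_i)\chi(\varphi(y_i))|\varphi(y_i)|^2,\qquad g_j=\sum_i\tau_i\,d\varphi(v_j)(y_i),\qquad g_p=\sum_i\tau_i\,d\varphi(e_p)(y_i).$$
Fix a smooth $\theta\ge0$ on $\mathbb C$ which vanishes exactly on $|g|\le1/2$. Put
$$\mathcal D=g_0+\sum_{j=1}^q\theta(g_j)|g_j|^2+\sum_{p\in\Sigma}|g_p|^2,$$
$$V=\frac1{\mathcal D}\Big(v_0+\sum_{j=1}^q\theta(g_j)\bar g_j\,v_j+\sum_{p\in\Sigma}\bar g_p\,e_p\Big).$$
Where $\mathcal D>0$, the field $V$ is smooth, is tangent to the hypersurfaces $\tau_i=0$, and satisfies $d\Theta(V)=1$.

**Lemma 4.1.** *Given $\delta>0$, there is $q$ such that, for every $n$, we have $\mathcal D\ge1/q$ on the set*
$$\mathcal K=\Big\{\sum|\tau_i|\le M,\quad y_i\in\hat X(r)\text{ for all }i,\quad\operatorname{dist}(\Theta,F)\ge\delta/2\Big\}.$$

*Proof.* Suppose not. For each $q$ there is then a point of $\mathcal K$, for some $n=n(q)$, with $\mathcal D<1/q$.

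Let $\nu_i$ be an integer nearest to $\tau_i$, so that $\sum|\nu_i|\le2M$. Since $g_0<1/q$,
$$\sum_{y_i\in A}|\tau_i-\nu_i|\le\frac{g_0}{4\varepsilon'^2}+\frac1q\longrightarrow0.$$
Along a subsequence, the measures $\sum\tau_i\delta_{y_i}$ on $\hat X(r)$ therefore converge weakly to $\mu=\mu'+\mu''$, where:

- $\mu'=\lim\sum_{y_i\in A}\nu_i\delta_{y_i}$ is a finite sum of integer point masses, of total variation $\le2M$;
- $\mu''$ is supported in the discs $U_{\hat p}(\varepsilon)$ centred at zeros of $\varphi$.

Also $\Theta\to\int\varphi\,d\mu$. We show that this limit belongs to $F$, which is a contradiction.

Put $U=\bigcup_{p\in\Sigma}U_p(\varepsilon)$. For $x\in\pi(\hat X(r))\setminus U$, the covector
$$\lambda(x)=\sum_{\pi(y)=x}\mu'(\{y\})\,d\varphi(y)$$
is an integer multiple of $\sqrt Q\,dx$.

For each fixed $j$ we have $\theta(g_j)|g_j|^2\to0$, hence $|\int d\varphi(v_j)\,d\mu|\le1/2$. By density, this holds for every continuous field of norm $\le1$ with compact support in $X\setminus S$. A field concentrated near $x$ gives $|\lambda(x)|\le1/2$. Thus $\lambda(x)=0$.

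It follows that the atoms outside $\pi^{-1}(U)$ contribute nothing to $\int d\varphi(e_p)\,d\mu$. Since $g_p\to0$, we obtain
$$\sum_{\pi(\hat p)=p}\int_{U_{\hat p}(\varepsilon)}\big(\varphi-\varphi(\hat p)\big)\,d\mu=0\qquad(p\in\Sigma).$$
Consequently
$$\int\varphi\,d\mu=\sum_{\pi(\hat p)\in\Sigma}\varphi(\hat p)\,\mu\big(U_{\hat p}(\varepsilon)\big)+\sum_{x\notin U}\ \sum_{\pi(y)=x}\mu'(\{y\})\,\varphi(y).$$
In the first sum we may replace $\mu$ by $\mu'$, because $\mu''$ only charges discs with $\varphi(\hat p)=0$. In the second sum, move each $x$ to one of the $p_a$ along a path of length $<r+1$ whose interior avoids $S$. By (4.1), the inner sum does not change. The result is an element of $F$. ∎

### 4.3. The flow

Fix this $q$. Let $\gamma$ be a path from $\zeta_0$, of length $<L$, at distance $>\delta/2$ from $F$. Consider the flow of the field $\gamma'(t)V$, starting on $Z(\zeta_0)$. Along it, $\Theta=\gamma(t)$.

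**Lemma 4.2.** *This flow is defined for all $t$, and it has the following properties.*

1. *Each pair $(\tau_i,y_i)$ stays in a compact subset of $\mathcal T\times Y$ independent of $n$.*
2. *Each distance $|x_{i+1}-x_i|$ stays larger than $C^{-1}$ times its initial value.*
3. *In the Euclidean metric of the coordinates $(\tau_i,x_i)$, we have $|V|\le C\sqrt n$, and volumes of any dimension are multiplied by at most $e^{Cn}$.*

*Proof.* We first show that a trajectory cannot leave $\mathcal K$. Since $|\varphi|\ge\varepsilon'$ on the support of $\chi$,
$$\sum|\dot\tau_i|\le\frac{|\gamma'|\,g_0}{\varepsilon'\mathcal D}\le\frac{|\gamma'|}{\varepsilon'}.$$
Initially $\sum|\tau_i|\le1/4$, so this sum stays $<M$.

Outside the discs $U_{\hat p}(3\varepsilon)$, the flat speed of $y_i$ is at most
$$\frac{|\gamma'|}{\mathcal D}\sum_j\theta(g_j)|g_j|\le2|\gamma'|.$$
So the part of its trajectory outside these discs has length $\le2L$. Two distinct discs are at least $2\varepsilon$ apart, and each has diameter at most $6\varepsilon$. Replace the part of the trajectory between its first entry into a disc and its last exit from it by a shortest path, and do the same for the discs met afterwards. At most $L/\varepsilon+1$ discs are involved. Hence $y_i$ moves a distance at most $8L+6\varepsilon$, and stays in the interior of $\hat X(r)$.

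On $\mathcal K$, the functions $g_0,g_j,g_p$ and $1/\mathcal D$ are bounded independently of $n$. Along a given trajectory, all the $x_i$ are therefore moved by the same time-dependent field on $\mathbb C$. This field vanishes on $S$ and has Lipschitz constant $\le C|\gamma'|$. Gronwall's lemma gives (2), and keeps the $x_i$ at distance $\ge1/C$ from $S$. Their paths have bounded length, so the $y_i$ stay in a compact subset of $Y$.

Next, $|\dot\tau_i|\le C|\gamma'|\operatorname{dist}(\tau_i,\mathbb Z)$. The point $\tau_i$ lies in the principal disc $|\tau|\le1/4$ until it first reaches the boundary of that disc. From then on, it follows a path of bounded length at distance $\ge1/C$ from $\mathbb Z$. This proves (1), and with it the existence of the flow.

Finally, $V=\sum_kc_kw_k$, where the $w_k$ are the $1+q+|\Sigma|$ fields of Section 4.2 and the $c_k$ are scalar functions. Each component of $w_k$ and each first partial derivative of $c_k$ is bounded along the trajectories. Hence $|w_k|$ and $|dc_k|$ are $O(\sqrt n)$. In
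$$DV=\sum_kc_k\,Dw_k+\sum_kw_k\otimes dc_k,$$
the first sum is block diagonal, with $n$ bounded blocks. The second has bounded rank and norm $O(n)$. So the trace norm of $DV$ is $O(n)$.

The logarithmic derivative of the volume of a transported frame is the trace of a compression of $D(\gamma'V)$. It is thus at most $Cn|\gamma'|$, which proves (3). ∎

### 4.4. End of the proof

Let $Z_\gamma$ be the image of $Z(\zeta_0)$ under the flow, and let $\iota_V$ denote contraction with $V$.

**Lemma 4.3.** *The function $\hat N_n$ continues analytically along $\gamma$, and its value at the endpoint is $\int_{Z_\gamma}\iota_V\omega$.*

*Proof.* Let $G(\gamma)$ be the integral of $\omega$ over the chain swept out by $Z(\zeta_0)$. Consider a homotopy, with fixed endpoints, through paths of the kind allowed in Section 4.3. It sweeps out a chain whose boundary consists of the two swept chains and of pieces lying in hypersurfaces $\Theta=\text{const}$ or $\tau_i=0$. The form $\omega$ is closed and vanishes on complex hypersurfaces. By Stokes' theorem, $G(\gamma)$ is invariant under the homotopy. So $G$ is locally a function of the endpoint.

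Since $\omega$ is complex-linear in each argument, the derivative of $G$ in a direction $c\in\mathbb C$ is $c\int_{Z_\gamma}\iota_V\omega$. This expression depends continuously on the endpoint, so $G$ is holomorphic.

Near $\zeta_0$, interpolate linearly between $V$ and the field $\Theta^{-1}\sum\tau_i\partial_{\tau_i}$, which transports the chains $Z(\zeta)$. The same use of Stokes' theorem, together with (3.1), gives $G'=\hat N_n$ there. ∎

We now estimate this integral, parametrising $Z_\gamma$ by the initial values $(s_i,y_i)$. By Lemma 4.2:

- the product of the matrices $b$ is at most $C^n$;
- $|K_n|$ is at most $C^n$ times the initial value of $\prod_{i<n}|x_{i+1}-x_i|^{-1}$;
- $|V|$ times the volume element is at most $C^n\,ds\,|dx_1|\cdots|dx_n|$, in the initial variables.

The simplex $\sum s_i=1$ has measure $1/(n-1)!$. Using (2.3) with $h=1$, we obtain (3.2). This proves Theorem 3.1, and hence Theorems 2.2 and 1.2. ∎

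## 5. Toeplitz determinants with Fisher–Hartwig singularities

Let $T_n$ be the $n\times n$ Toeplitz determinant with symbol
$$e^{W(x)}\prod_{j=1}^m(1-x/w_j)^{\alpha_j+\beta_j}(1-w_j/x)^{\alpha_j-\beta_j},\qquad|x|=1.$$
The $w_j$ are distinct points of the unit circle. Assume
$$\operatorname{Re}\alpha_j>-\tfrac12,\qquad\alpha_j\pm\beta_j\notin\{-1,-2,\dots\},\qquad|\operatorname{Re}(\beta_j-\beta_k)|<1.$$
Assume that $W$ is holomorphic near the unit circle and continues along every path in $\mathbb C^*\setminus S_0$, where $S_0$ is closed and discrete in $\mathbb C^*$. Split its Laurent series as $W_-+W_0+W_+$, according to the sign of the exponent. Put $u_j=w_j^nn^{-2\beta_j}$.

We use the following facts from the analysis of Deift, Its and Krasovsky [DIK, Section 4]. One has $T_{n-1}/T_n=e^{-W_0}R_{22}(0)$, where $R$ solves a Riemann–Hilbert problem which has small norm after a constant diagonal conjugation. Its jumps are exponentially close to $1$, except on circles about the $w_j$. On these circles they have the expansions
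$$E_j\,\tilde\Psi_j\big(n\log(x/w_j)\big)\,E_j^{-1},\qquad E_j=\operatorname{diag}\big(u_je_j(x),1\big).$$
Here $\tilde\Psi_j(\xi)=1+O(1/\xi)$ has determinant $1$, and its entries are series ${}_2F_0(\cdot,\cdot;\pm1/\xi)$, up to constants and powers of $\xi$. The function $e_j$ is holomorphic and nonzero near $w_j$, and it is a constant multiple of
$$e^{W_+-W_-}\big(\log(x/w_j)\big)^{-2\beta_j}\prod_k(1-x/w_k)^{\alpha_k+\beta_k}(1-w_k/x)^{\beta_k-\alpha_k}.$$
Solving the formal problem, with the $u_j$ as parameters, gives the complete expansion
$$e^{W_0}\frac{T_{n-1}}{T_n}\sim\sum_{\ell\in\mathbb Z^m,\ \sum\ell_j=0}u^\ell\,\tilde f_\ell(n),\qquad\tilde f_\ell\in n^{-\sum|\ell_j|}\,\mathbb C[[n^{-1}]].$$

**Corollary 5.1.** *Every $\tilde f_\ell$ is resurgent. Its singularities lie in the group generated by all determinations of $\log(s/s')$, for $s,s'\in S_0\cup\{w_1,\dots,w_m\}$.*

*If $m=1$, the complete expansion of $T_n\,e^{-nW_0}n^{\beta_1^2-\alpha_1^2}$ is resurgent.*

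*Proof.* Take $X=\mathbb C^*$, $Q=x^{-2}$ and $S=S_0\cup\{w_j\}$.

The functions $W_\pm$ continue along every path in $X\setminus S$. Indeed, each time the path crosses a fixed annulus about the unit circle, we rewrite $W_\pm$ as $W-W_0-W_\mp$. Thus (H1) and (H2) hold for fixed $u$.

The estimates of Theorem 3.1 are uniform for $|u_j|=1$. Integrating $u^{-\ell}\tilde R_{22}(0)$ over this torus proves the first claim.

If $m=1$, only $\tilde f_0$ occurs. By the Fisher–Hartwig theorem [DIK], the normalised determinant has a nonzero limit. Its logarithm has, up to a constant, an expansion $\tilde l(n)$ without constant term, which satisfies
$$\tilde l(n)-\tilde l(n-1)=-\log\tilde f_0(n)+(\alpha_1^2-\beta_1^2)\log(1-1/n).$$
The right side is $O(n^{-2})$, and it is resurgent by [KS1, KS2]. The series $\hat l$ is its Borel transform divided by $1-e^\zeta$. So $\tilde l$ is resurgent, and so is $e^{\tilde l}$, again by [KS1, KS2]. ∎

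The case $m=1$ includes the row spin correlation of the two-dimensional Ising model at the critical temperature.

## 6. Proof of Theorem 1.3 – the cusp anomalous dimension

The reduction of (1.1) to confluent hypergeometric functions goes back to Basso and Korchemsky [BK]. We recast it as a Riemann–Hilbert problem to which Theorem 1.2 applies.

### 6.1. A Wiener–Hopf equation

Let $\mathcal H$ be the space of entire functions of exponential type $\le1$ with $\int_{\mathbb R}|t||f(t)|^2dt<\infty$. The functions $J_j(t)/t$, $j\ge1$, are orthogonal in $\mathcal H$, with squared norms $1/j$.

They are also complete. By dilation and mollification, the Fourier transforms of $C_c^\infty(-1,1)$ are dense in $\mathcal H$. Such test functions have rapidly convergent expansions in the functions $\sqrt{1-u^2}\,U_{j-1}(u)$, where $U_j$ is the Chebyshev polynomial of the second kind. The Fourier transforms of these functions are multiples of $J_j(t)/t$.

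Put $f=\sum2j\epsilon_jy_jJ_j(t)/t$, with $\epsilon_j=1$ for odd $j$ and $\epsilon_j=i$ for even $j$. Then $\Gamma_{\rm cusp}=4g^2f(0)$. Testing against $\bar\epsilon_jJ_j(t)/t$ shows that (1.1) is equivalent to
$$\frac14\int_{\mathbb R}\Big(|t|+\frac{|t|-it}{e^{|t|/2g}-1}\Big)f(t)u(t)\,dt=u(0)\qquad\text{for all }u\in\mathcal H.$$
The weight is $O(1+|t|)$ and has real part $\ge|t|$. By the Lax–Milgram lemma, the solution exists and is unique.

Now set
$$z=8\pi g,\qquad\xi=zx,\qquad t=-i\xi/2,\qquad\beta=\tfrac14,$$
$$D=\operatorname{diag}(D_1,D_2),\qquad D_1=\frac{\Gamma(\frac34-x)}{\Gamma(1-x)},\qquad D_2=\frac{\Gamma(\frac14+x)}{\Gamma(1+x)}.$$
By the reflection formula, the weight equals $4\pi g\,e^{\mp i\pi\beta}/(D_1D_2)$ for $x\in\pm i\mathbb R_+$. With $f_*=8\pi^3g^2f$, the problem becomes
$$\frac1{2\pi i}\int_{i\mathbb R}\frac{e^{\mp i\pi\beta}f_*u}{D_1D_2}\,dx=u(0),\qquad\Gamma_{\rm cusp}=\frac{f_*(0)}{2\pi^3}.\tag{6.1}$$

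### 6.2. The Riemann–Hilbert problem

Let $U(a,1,\xi)$ be Tricomi's function. Define the column vectors
$$\mathbf c=e^{\xi/2}\begin{pmatrix}U(-\beta,1,-\xi)\\[2pt]-\frac{\Gamma(1-\beta)}{\Gamma(\beta)}U(1-\beta,1,-\xi)\end{pmatrix},\qquad \mathbf a=e^{-\xi/2}\begin{pmatrix}-\frac{\Gamma(1+\beta)}{\Gamma(-\beta)}U(1+\beta,1,\xi)\\[2pt]U(\beta,1,\xi)\end{pmatrix},$$
$$\mathbf w=e^{-\xi/2}\begin{pmatrix}\Gamma(1+\beta)\,{}_1F_1(1+\beta;1;\xi)\\[2pt]\Gamma(1-\beta)\,{}_1F_1(\beta;1;\xi)\end{pmatrix}.$$
Kummer's connection formulas [DLMF, §13.2] give
$$\mathbf w=e^{\pm i\pi\beta}(\mathbf c+\mathbf a)\quad(\pm\operatorname{Im}\xi>0),\qquad \mathbf a+\tfrac{\sin\pi\beta}{\pi}\,\mathbf w\log\xi\ \text{ is entire.}\tag{6.2}$$

Let $\Psi_{\rm n}$ and $\Psi_{\rm s}$ be the matrix with columns $e^{-\xi/2}(-\xi)^{-\beta}\mathbf c$ and $e^{\xi/2}\xi^\beta\mathbf a$, in the upper and the lower half-plane respectively. Continue both analytically through the two real half-axes. For $\operatorname{Re}\xi>0$ and $\operatorname{Re}\xi<0$ respectively, put
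$$\Psi_{\rm e}=\big(e^{-\xi/2}\xi^{-\beta}\mathbf w,\ e^{\xi/2}\xi^\beta\mathbf a\big),\qquad\Psi_{\rm w}=\big(e^{-\xi/2}(-\xi)^{-\beta}\mathbf c,\ e^{\xi/2}(-\xi)^\beta\mathbf w\big).$$
By (6.2),
$$\Psi_{\rm e}=\Psi_{\rm n,s}\big(1+e^{\pm i\pi\beta}e^{-\xi}\xi^{-2\beta}E_{21}\big),\qquad\Psi_{\rm w}=\Psi_{\rm n,s}\big(1+e^{\pm i\pi\beta}e^{\xi}(-\xi)^{2\beta}E_{12}\big).\tag{6.3}$$
Here the $E_{ij}$ are the matrix units, and the upper sign goes with ${\rm n}$.

The four matrices have a common expansion $\tilde\Psi=1+O(1/\xi)$, obtained from
$$\xi^aU(a,1,\xi)\sim\sum_k\frac{(a)_k^2}{k!\,(-\xi)^k}\qquad(|\arg\xi|<3\pi/2).$$
Their common determinant $\det(\mathbf w,\mathbf a)$ is entire and tends to $1$, so it equals $1$. The Borel transforms of the entries of $\tilde\Psi^{\pm1}$ are Gauss hypergeometric functions, singular only over $0$ and $\pm1$.

Let $z$ be large and complex. A *system of rays* consists of two non-real rays from $0$ in the $x$-plane, possibly equal, on which $\operatorname{Re}\xi>0$, together with their opposites. It cuts the plane into four sectors ${\rm e,n,w,s}$, where ${\rm e}$ and ${\rm w}$ may be empty. This defines a piecewise holomorphic matrix $\Psi(zx)$. Put
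$$j_{\rm e}=e^{-\xi}\xi^{-2\beta}D_1/D_2,\qquad j_{\rm w}=e^\xi(-\xi)^{2\beta}D_2/D_1.$$
We seek a matrix $M$, holomorphic in each sector and tending to $1$ at infinity, such that on the rays
$$M_{\rm e}=M_{\rm n,s}\big(1+e^{\pm i\pi\beta}j_{\rm e}E_{21}\big),\qquad M_{\rm w}=M_{\rm n,s}\big(1+e^{\pm i\pi\beta}j_{\rm w}E_{12}\big),\tag{6.4}$$
and such that $R_0:=M\,D^{-1}\Psi^{-1}D$ is holomorphic for $|x|<1/4$.

Consider the matrix equal to $R_0$ for $|x|<1/8$ and to $M$ outside. Its jumps are analytic. They are exponentially close to $1$ on the rays, and equal to $1+O(1/z)$ on the circle.

The standard theory of small-norm problems [DKMVZ, §7] therefore applies. For large $z$ there is a unique solution. It is holomorphic in $z$, has determinant $1$, and is $1+O(1/z)$ uniformly. Its asymptotic expansion is the solution of the formal problem with
$$p_1=0,\qquad J_1=D^{-1}\tilde\Psi(zx)^{-1}D.$$
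This formal problem satisfies (H1) and (H2) with $X=\mathbb C$, $Q=1$ and $S=\frac14\mathbb Z$.

### 6.3. Resurgence

Take $z>0$ and the rays of arguments $\pm\pi/4$, $\pm3\pi/4$.

**Lemma 6.1.** *Put $G=R_0(0)^{-1}R_0'(0)$ and $c=\Gamma(\frac34)^2/\big(\Gamma(\frac14)\Gamma(\frac54)\big)$. Then*
$$\Gamma_{\rm cusp}=\frac1{4\pi}\big(z-6\log2+G_{11}-G_{22}+c\,G_{12}-c^{-1}G_{21}\big).\tag{6.5}$$

*Proof.* Define a row vector $\varrho$ by
$$\varrho\,R_0(0)D(0)^{-1}v=-\det(\mathbf w(0),v)\qquad\text{for all }v\in\mathbb C^2.$$
Write $\varrho M=(m_1,m_2)$, and set
$$Y_1=(-\xi)^\beta m_1/D_1\ \text{ outside sector e},\qquad Y_2=\xi^{-\beta}m_2/D_2\ \text{ outside sector w}.$$
By (6.4), these functions are holomorphic in the left and right half-planes respectively. Stirling's formula shows that they are $O(|x|^{1/2})$ at infinity. Define
$$\Phi=\begin{cases}e^{\xi/2}\xi^\beta D_2m_1&\text{in e},\\ e^{-\xi/2}(-\xi)^{-\beta}D_1m_2&\text{in w},\\ e^{\pm i\pi\beta}D_1D_2\big(e^{\xi/2}Y_1+e^{-\xi/2}Y_2\big)&\text{in n and s}.\end{cases}$$
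By (6.4), these expressions match on the rays. Near $0$,
$$\Phi=D_1D_2\,\varrho R_0D^{-1}\mathbf w,\qquad Y_1=e^{-\xi/2}\varrho R_0D^{-1}\mathbf c,\qquad Y_2=e^{\xi/2}\varrho R_0D^{-1}\mathbf a.$$
So $\Phi$ is entire and $\Phi(0)=0$. From (6.2) and $\det(\mathbf w,\mathbf a)=1$ we also get
$$Y_1=1+O(x\log x),\qquad Y_2=-1+O(x\log x).$$

The function $\Phi/x$ is $O(|x|^{-3/2}e^{|\operatorname{Re}\xi|/2})$ at infinity, so it belongs to $\mathcal H$. The test functions $u=J_j(t)/t$ satisfy the same bound. For $f_*=\Phi/x$, the integral in (6.1) is
$$\frac1{2\pi i}\int_{i\mathbb R}u\,\big(e^{\xi/2}Y_1+e^{-\xi/2}Y_2\big)\frac{dx}x.$$
Take principal values at $0$. Close the contour to the left in the first term and to the right in the second. The result is $\frac12u(0)\big(Y_1(0)-Y_2(0)\big)=u(0)$. Hence $\Phi/x$ solves (6.1), and $\Gamma_{\rm cusp}=\Phi'(0)/2\pi^3$.

Finally,
$$\Phi'(0)=-(D_1D_2)(0)\,\det\Big(\mathbf w(0),\ z\mathbf w'(0)+\big(DGD^{-1}-D^{-1}D'\big)(0)\,\mathbf w(0)\Big).$$
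We have
$$\mathbf w(0)=\big(\Gamma(\tfrac54),\Gamma(\tfrac34)\big)^T,\qquad\mathbf w'(0)=\big(\tfrac34\Gamma(\tfrac54),-\tfrac14\Gamma(\tfrac34)\big)^T,$$
$$(D_1D_2)(0)=\pi\sqrt2,\qquad\big(\log(D_2/D_1)\big)'(0)=-6\log2.$$
Substitution gives (6.5). ∎

This proves that the asymptotic expansion exists. Since $\det R_0=1$, the entries of $G$ are polynomials in those of $R_0(0)$ and $R_0'(0)$. By Theorem 1.2 and [S], their expansions in $z^{-1}$ are resurgent with singularities in $\frac14\mathbb Z$. As $z=8\pi g$, this is part (1) of Theorem 1.3.

The first order of (2.1) gives $a_0=-3\log2/2\pi$ and $a_1=-\mathrm K/8\pi^2$, where $\mathrm K$ is Catalan's constant. These agree with [BKK].

### 6.4. Summability and the first singularity

Let $M$ and $M'$ correspond to two systems of rays, for the same $z$. They satisfy the same relations (6.4), whose coefficients are meromorphic. So $T=M'_{\rm n}M_{\rm n}^{-1}$ extends meromorphically to $\mathbb C$, and $T=R_0^{M'}(R_0^{M})^{-1}$ near $0$.

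Between the rays of the two systems, $T$ has the form
$$M'(1+k\,j_{\rm e}E_{21})M^{-1}\qquad\text{or}\qquad M'(1+k\,j_{\rm w}E_{12})M^{-1},$$
where $k$ is constant on each sector. Elsewhere $T=M'M^{-1}$. Thus $T$ has only simple poles, located at the poles of $j_{\rm e}$ or $j_{\rm w}$ between the rays. On the circles $|x|=N+1/8$, with $N\to\infty$ an integer, the ratios $(D_1/D_2)^{\pm1}$ grow polynomially, so $T\to1$. By Cauchy's theorem,
$$T(x)=1+\sum_{\sigma}\frac{\operatorname{Res}_\sigma T}{x-\sigma}.\tag{6.6}$$
The poles $\sigma$ are real and nonzero, and the residues are $O(|z\sigma|^Ce^{-|\operatorname{Re}z\sigma|})$.

Take the two rays equal, of argument $\vartheta$. By (6.6), $R_0$ does not depend on $\vartheta$ as long as $\vartheta$ stays in $(0,\pi)$, or in $(-\pi,0)$. The right side of (6.5) therefore defines two functions $\Gamma^+$ and $\Gamma^-$, on the sectors
$$-\tfrac{3\pi}2<\arg z<\tfrac\pi2\qquad\text{and}\qquad-\tfrac\pi2<\arg z<\tfrac{3\pi}2.$$
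They have the same asymptotic expansion as $\Gamma_{\rm cusp}$. By (6.6), their difference is exponentially small on closed subsectors of both overlaps.

The Ramis–Sibuya theorem shows that the expansion holds in the Gevrey-1 sense. Both sectors have opening greater than $\pi$, so Watson's theorem identifies $\Gamma^\pm$ with the Borel sums in the directions $\pm\vartheta\in(0,\pi)$. See [LR] for both theorems.

Now let $z>0$. Take for $M'$ the solution of Section 6.3, and for $M$ the solution defining $\Gamma^\pm$. The nearest pole is $x=-1/4$. There $k=-e^{\pm i\pi\beta}$, and
$$\operatorname{Res}_{-1/4}j_{\rm w}=r_0:=\frac{\Gamma(5/4)}{\Gamma(3/4)}\,(z/4)^{1/2}e^{-z/4}.$$
All other poles have modulus at least $3/4$. Near $x=0$ we thus have
$$T=1-e^{\pm i\pi\beta}r_0\,\frac{E_{12}+O(1/z)}{x+1/4}.$$
Multiplication of $R_0$ by $T$ changes $G$ by $16e^{\pm i\pi\beta}r_0\big(E_{12}+O(1/z)\big)$. By (6.5),
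$$\Gamma_{\rm cusp}-\Gamma^\pm=\frac{4c}\pi\,e^{\pm i\pi/4}\,r_0\big(1+O(1/z)\big)=\frac{1\pm i}8\,\mathfrak m^2\big(1+O(1/g)\big).$$
This proves part (2).

In particular, $\Gamma^+-\Gamma^-\sim-\frac i4\mathfrak m^2$ as $g\to+\infty$. For $z<0$, the poles in (6.6) have modulus at least $1$, so $\Gamma^+-\Gamma^-=O(|g|^Ce^{-8\pi|g|})$ there. The Cauchy–Heine formula [LR] now gives, for any large fixed $g_0$,
$$a_k\sim\frac1{2\pi i}\int_{g_0}^\infty(\Gamma^+-\Gamma^-)\,g^{k-1}\,dg\sim-\frac{\Gamma(k+1/2)}{4\pi\,\Gamma(5/4)^2\,(2\pi)^k}.$$
This proves part (3). ∎
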